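\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\tr}{{\rm tr}\,}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\title{The adiabatic limit of the Lyapunov exponent for arbitrary Stokes geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider a periodic Schr\"odinger operator with open gaps, perturbed by a slowly varying real or complex trigonometric polynomial with harmonics of both signs. We prove that, for all complex energies outside countably many curves, the Lyapunov exponent has an adiabatic limit. Locally, this limit is the largest of finitely many actions of the iso-energy curve. In consequence, the eigenvalues have a limiting distribution carried by analytic arcs. The proof uses no Stokes diagram: we follow a slow renormalization of the equation, which dilates all the actions.
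\vskip.3cm\noindent\textsc{R\'esum\'e.}
Pour un op\'erateur de Schr\"odinger p\'eriodique perturb\'e par un polyn\^ome trigonom\'etrique lentement variable, nous montrons que l'exposant de Lyapunov admet une limite adiabatique hors d'une famille d\'enombrable de courbes. Cette limite est localement le maximum d'un nombre fini d'actions, et les valeurs propres se r\'epartissent sur des arcs analytiques.
\end{abstract}
\setcounter{section}{-1}
\maketitle

\section{Introduction}

This paper deals with the equation
\begin{equation}\label{eq}
-\psi''(x)+\bigl(V(x)+W(\e x+\zeta)\bigr)\psi(x)=E\psi(x),\qquad x\in\R,
\end{equation}
as $\e\downarrow0$. We assume the following.
\begin{description}
\item[(V)] $V\in L^2_{loc}$ is real and $1$-periodic, and all the gaps of $H_0=-d^2/dx^2+V$ are open.
\item[(W)] $W=\sum_{l=-d_-}^{d_+}W_le^{il\zeta}$ has complex coefficients, $d_\pm\ge1$, and $W_{d_+}W_{-d_-}\ne0$. Its smallest period is $2\pi$.
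\end{description}
Condition (V) is generic, and it holds for the Mathieu potential. The condition on the period of $W$ can always be met by rescaling $\e$.

\subsection{Asymptotic methods}
Fedotov and Klopp created a complex WKB method for \eqref{eq} in \cite{FK1}. With it, they computed monodromy matrices and Lyapunov exponents for several configurations of the Stokes lines \cite{FK2,FK4,FK5}. The local part of the method is general. The global part consists in continuing the asymptotics over a period of $W$, and is done anew for each configuration. The tools for this are collected in \cite{FK3}. There, the authors observe that these tools sufficed in all their examples, and they leave the general statement aside.

For $V=0$, the global problem is governed by one quadratic differential and is classical \cite{Fed}. For $V\ne0$, there is a differential $(\kappa-\pi n)^2d\zeta^2$ for each $n\in\Z$, where $\kappa$ is the complex momentum, and their trajectories cross. The same happens for difference equations. There, the resulting networks are expected to express the monodromy through actions, and examples have been worked out \cite{GHN,DL}.

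The difficulty is most visible for complex potentials. Eigenvalues are observed to follow a few curves rather than to fill the range of the symbol; see \cite{Sh} for this problem. Klopp and Oltman \cite{KO} recently determined the curves for the discrete Mathieu operator with nonreal coupling, using complex WKB analysis and Aubry duality; see also \cite{BO}. For general analytic symbols, there are upper bounds for determinants \cite{MS} and quantization rules near the self-adjoint case \cite{DLF}.

\subsection{The main results}
Let $A_\e(\zeta)$ be the transfer matrix of \eqref{eq} from $x=0$ to $x=1$. For any $2\pi$-periodic matrix function $A$, put
\begin{equation}\label{L}
\begin{gathered}
A^{(n)}(\zeta)=A(\zeta+(n-1)\e)\cdots A(\zeta+\e)A(\zeta),\\
L(\e,A)=\lim_{n\to\infty}\frac1{2\pi n}\int_0^{2\pi}\log\|A^{(n)}(\zeta)\|\,d\zeta .
\end{gathered}
\end{equation}
The Lyapunov exponent of \eqref{eq} is $\Theta(E,\e)=L(\e,A_\e)$.

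Let $\Delta$ be the Hill discriminant of $H_0$, and let $E_1<E_2<\dots$ be the band edges. The {\it iso-energy curve} is
\[
\{(\zeta,\kappa)\in(\C/2\pi\Z)^2:\ 2\cos\kappa=\Delta(E-W(\zeta))\}.
\]
We call $E\in\C$ {\it regular} if it is not the sum of a band edge and a critical value of $W$. The other energies form a discrete set. The {\it action} of an integer cycle $\gamma$ on the curve is
\begin{equation}\label{S}
S_\gamma=\frac1{2\pi}\oint_\gamma\eta,\qquad
\eta=\im\kappa\,d\re\zeta-\im\zeta\,d\re\kappa .
\end{equation}
Locally, $\eta$ differs from $\im(\kappa\,d\zeta)$ by an exact form. So it is closed, and $S_\gamma$ is locally harmonic in $E$.

\begin{Th}\label{T1}
Assume {\rm(V)} and {\rm(W)}. There is a subharmonic function $\Theta_0$ on $\C$ with the following properties.
\begin{enumerate}
\item For all $E$ outside countably many analytic arcs, $\Theta(E,\e)\to\Theta_0(E)$ as $\e\downarrow0$.
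\item Near any regular energy, $\Theta_0=\max_{\gamma\in\mathcal F}S_\gamma$ for a finite set $\mathcal F$ of integer cycles.
\end{enumerate}
\end{Th}

There is no assumption on the Stokes lines, no genericity assumption on $W$, and no arithmetic condition on $\e$. As far as we know, even the existence of the limit is new in this generality. It can be computed from an ordinary differential equation; see \eqref{formula} and section~\ref{s:gen}.

For $\e=2\pi/N$, consider \eqref{eq} with the condition $\psi(x+N)=e^{i\vartheta}\psi(x)$. Let $\nu_N$ be the counting measure of the eigenvalues, with algebraic multiplicities, divided by $N$.

\begin{Th}\label{T2}
For almost all $(\zeta,\vartheta)\in\R^2$, the measures $\nu_N$ converge vaguely to $\nu=\frac1{2\pi}\nabla^2\Theta_0$. The measure $\nu$ has no atoms. Near any regular energy, it is carried by finitely many analytic arcs. Each arc satisfies an equation $S_\gamma(E)=0$ and carries the Bohr--Sommerfeld density
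\[
\frac1{4\pi^2}\Bigl|\oint_\gamma\partial_E\kappa\,d\zeta\Bigr|\,|dE|.
\]
\end{Th}

For real $W$, the limit at real phase is known, and the new information concerns complex phases. Write $\Theta(E,\e,y)$ and $\Theta_0(E,y)$ for the functions attached to $W(\cdot+iy)$. The first one is the complexified exponent on which Avila's theory \cite{A} is built.

\begin{Cor}\label{C1}
For any $Y>0$, the function $\sup_{|y|\le Y}|\Theta(E,\e,y)-\Theta_0(E,y)|$ tends to $0$ in $L^1_{loc}(\R,dE)$.
\end{Cor}

The exceptional arcs may include intervals of the real axis. On them, the exponent can drop inside exponentially small energy windows \cite{FK2}. We do not describe these windows.

\subsection{The approach and its strategy}
The equation $\Psi(\zeta+\e)=A(\zeta)\Psi(\zeta)$ involves two translations, $\e$ and $2\pi$. We replace them by $\e$ and $2\pi-\e$, and rescale. This is a slow version of the monodromization of Buslaev and Fedotov \cite{BF}. It multiplies the step and the Lyapunov exponent by the same factor. To first order, it also multiplies all the actions by this factor. We repeat it a number of times of order $1/\e$ and obtain the {\it Comparison Principle}: dilating the actions dilates the limiting exponent.

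The iso-energy curve has infinite genus, but the Comparison Principle involves only a bounded part of it. So we may replace the curve by an algebraic one. We then dilate the actions by a very large factor, after which a rough large coupling bound is precise enough.

The dilation is a Whitham flow. That such flows are described by real or imaginary parts of periods goes back to Boutroux; see \cite{Kr}, and \cite{KS} for the related attractor flow. We also use forms of the avalanche principle \cite{GS}, of the elimination of non-resonant harmonics \cite{HY}, and of the complexification argument of \cite{SS}.

\subsection{The structure of the paper}
Section~\ref{s:act} introduces the actions and states a general theorem and the Comparison Principle. Section~\ref{s:flow} treats trigonometric polynomials, and section~\ref{s:gen} proves the general theorem. In section~\ref{s:schr}, we apply it to \eqref{eq}. The proof of the Comparison Principle is postponed to sections~\ref{s:cp} and~\ref{s:tools}.

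\section{The complex momentum and the actions}\label{s:act}

\subsection{Definitions}
Let $\T_\infty=\C/2\pi\Z$ and $\T_Y=\{\zeta\in\T_\infty:|\im\zeta|<Y\}$. A {\it symbol} is a holomorphic function $P$ on $\T_\infty$. Its {\it complex momentum} is defined by $2\cos\kappa=P(\zeta)$. This equation also defines a curve $\Gamma\subset\T_\infty^2$, which covers $\T_\infty$ twice. We denote by $\Gamma_Y$ its part over $\T_Y$. The {\it turning points} are the zeros of $P^2-4$. The actions $S_\gamma(P)$ are given by \eqref{S}.

\begin{Def}\label{reg}
A non-constant symbol is {\it regular} if its turning points are simple and if, for some $c>0$, there are arbitrarily large $Y$ such that $|P^2-4|\ge c$ on both lines $|\im\zeta|=Y$.
\end{Def}

Move a cycle of $\Gamma$ off the turning points and project it to $\T_\infty$. The class modulo $2$ of the projection, in the complement of the turning points, depends only on the homology class of the cycle.

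\begin{Def}
A cycle is {\it simple} if this class is the sum of two small circles around two distinct turning points, called its {\it ends}. A symbol is {\it resonant} if some simple cycle has zero action.
\end{Def}

For example, the lift of an arc joining two turning points is simple.

\subsection{The general theorem}
An {\it adiabatic family with symbol $P$} consists of a sequence of numbers $\e\downarrow0$ and of holomorphic maps $A_\e:\T_\infty\to SL(2,\C)$ such that
\[
A_\e=A+O(\e)\ \text{ locally uniformly},\qquad \tr A=P.
\]
We denote by $\Lambda(P)$ the set of limit points of $L(\e,A_\e)$ for all such families. It is not empty, since one can take
\[
A_\e=M_P:=\begin{pmatrix}P&-1\\1&0\end{pmatrix}.
\]
Cycles of neighboring curves are always identified by continuity.

\begin{Th}\label{T3}
Let $P$ be regular. There are $Y,\delta>0$ and a finite set $\mathcal F\subset H_1(\Gamma_Y,\Z)$ such that
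\[
\Lambda(Q)=\Bigl\{\max_{\gamma\in\mathcal F}S_\gamma(Q)\Bigr\}
\]
for every regular non-resonant symbol $Q$ with $|Q-P|<\delta$ on $\T_Y$.
\end{Th}

This covers difference equations as well as \eqref{eq}. Our main analytic tool is

\begin{Pro}[The Comparison Principle]\label{CP}
Let $P$ be regular. There are $Y,\delta>0$ with the following property. Let the symbols $P_0,P_1$ be $\delta$-close to $P$ on $\T_Y$, let $1\le s\le1+\delta$, and assume that
\[
S_\gamma(P_1)=s\,S_\gamma(P_0)\quad\text{for all }\gamma\in H_1(\Gamma_Y,\Z).
\]
Then $s\Lambda(P_0)\subset\Lambda(P_1)$. In particular, $\Lambda(P_0)=\Lambda(P_1)$ if $s=1$.
\end{Pro}

The height $Y$ will be such that $P$ has turning points inside $\T_Y$ and none on its boundary. We assume this in the next subsection.

\subsection{Variation of the actions}\label{s:var}
The word {\it odd} refers to the involution $\kappa\mapsto-\kappa$. The form $\eta$ is odd, so the actions over $\T_Y$ form a vector $S(Q)$ in the odd part $\mathcal H$ of $H^1(\Gamma_Y,\R)$. Fix loops avoiding the turning points. For $Q$ near $P$, one has
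\[
S(Q)=S(P)+\im Z(Q),\qquad Z_\gamma(Q)=\frac1{2\pi}\oint_\gamma(\kappa_Q-\kappa_P)\,d\zeta .
\]
The map $Z$ is holomorphic, with values in $\mathcal H\otimes\C$. Its derivative in the direction $g$ is
\begin{equation}\label{theta}
\frac1{2\pi}[\theta_g],\qquad \theta_g=-\frac{g\,d\zeta}{2\sin\kappa}.
\end{equation}
The form $d\zeta/\sin\kappa$ is holomorphic and has no zeros. Hence every odd holomorphic form on $\Gamma_Y$ is some $\theta_g$. On an open Riemann surface, holomorphic forms have arbitrary periods \cite[\S28]{Fo}. Truncating Fourier series, we find a complex space $\Omega$ of trigonometric polynomials such that $g\mapsto[\theta_g]$ is an isomorphism from $\Omega$ to $\mathcal H\otimes\C$, for all $Q$ near $P$. In particular, $Z$ is a submersion.

\section{Trigonometric polynomials: the dilation flow}\label{s:flow}

Fix $d\ge1$. Let $\mathcal P$ be the set of the symbols $P=\sum_{|l|\le d}p_le^{il\zeta}$ with $p_dp_{-d}\ne0$, and let $\|P\|=\max|p_l|$. The regular ones form the complement $\mathcal P^{reg}$ of a complex hypersurface.

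\subsection{Construction of the flow}
For $P\in\mathcal P^{reg}$, the curve $\Gamma$ has genus $2d-1$ and four punctures. Its odd real homology has dimension $4d$. Its even real homology is spanned by the preimage of a horizontal circle. The numbers $\log|p_{\pm d}|$ are actions of circles around the punctures.

\begin{Le}\label{coord}
The actions of a basis of odd cycles, together with $\arg p_d$ and $\arg p_{-d}$, are local coordinates on $\mathcal P^{reg}$.
\end{Le}
\begin{proof}
The dimensions agree. Let a tangent vector $g$ annihilate all these functions. Then its harmonics $\pm d$ vanish, so $\theta_g$ is holomorphic on the compactified curve. Its periods are real. Therefore $g=0$.
\end{proof}

So, for $s\ge1$ close to $1$, there is a unique path $P_s$ in $\mathcal P^{reg}$ with $P_1=P$, with constant $\arg p_{\pm d}$, and with
\begin{equation}\label{flow}
S_\gamma(P_s)=s\,S_\gamma(P)\quad\text{for all }\gamma.
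\end{equation}
In the time $\log s$, it is an orbit of a real analytic vector field. We call this the {\it dilation flow}. Cutting an orbit into short pieces and applying the Comparison Principle, we get
\begin{equation}\label{incl}
s\Lambda(P)\subset\Lambda(P_s)\quad\text{as long as $P_s$ exists.}
\end{equation}

\subsection{A rough bound}
\begin{Le}\label{rough}
If $P(\R)\cap[-2,2]=\emptyset$, then $\Lambda(P)=\{S_\gamma(P)\}$, where $\gamma$ is the lift of the real circle on which $\im\kappa>0$. For any $P\in\mathcal P$ and $\lambda\in\Lambda(P)$, one has $|\lambda-\log^+\|P\||\le C_d$, where $C_d$ depends only on $d$.
\end{Le}
\begin{proof}
In the first case, the limit matrix $A$ is hyperbolic on $\R$. A narrow cone field around its expanding direction is invariant for small $\e$. So $L\to\frac1{2\pi}\int_0^{2\pi}|\im\kappa|\,d\zeta$.

In general, the functions $y\mapsto L(\e,A_\e(\cdot+iy))$ are convex. Along a subsequence, they converge to a convex function $\lambda(y)\ge0$ with $\lambda(0)=\lambda$. Put $\tau(y)=\log^+\|P(\cdot+iy)\|$. The limit in \eqref{L} is an infimum. Letting $\e\to0$ and then $n\to\infty$, we bound $\lambda(y)$ by the mean logarithm of the spectral radius of $A$. Thus $\lambda(y)\le\tau(y)+C_d$. By convexity, $\lambda(y)$ is $d$-Lipschitz, and so is $\tau$.

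There is $y$ with $|y|\le C_d$ at which one monomial of $P$ is at least $4d$ times larger than each of the others. If $\tau(y)>\log4$, the first case applies on this line and gives $\lambda(y)\ge\tau(y)-\log4$. Otherwise, this inequality is trivial. The Lipschitz bounds carry it to $y=0$.
\end{proof}

\subsection{Completeness of the flow}
\begin{Pro}\label{complete}
If $P\in\mathcal P^{reg}$ is not resonant, then $P_s$ exists for all $s\ge1$.
\end{Pro}
\begin{proof}
Assume that the orbit exists only for $s<s_*<\infty$. By \eqref{incl} and Lemma~\ref{rough}, $\|P_s\|$ is bounded. By \eqref{flow}, so are $\log|p_{\pm d}|$. Hence the orbit stays in a compact subset of $\mathcal P$. We proceed in two steps.

{\bf 1.} {\it The velocity $g=s\,dP_s/ds$ is bounded.} By \eqref{theta} and \eqref{flow}, $\im\theta_g=\eta+du$ for a function $u$ on $\Gamma$. Take $Y$ large. Stokes' formula gives
\[
\|\theta_g\|^2:=\iint_{\Gamma_Y}\re\theta_g\wedge\im\theta_g
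=\iint_{\Gamma_Y}\re\theta_g\wedge\eta-\oint_{\partial\Gamma_Y}u\,\re\theta_g .
\]
The projections $\zeta$ and $\kappa$ have degrees $2$ and $2d$. So the area of $\Gamma_Y$ in $\T_\infty^2$, and with it the $L^2$ norm of $\eta$, is at most $C_Y$.

Since $\arg p_{\pm d}$ is constant, $\re\theta_g$ has zero integral over each of the four boundary circles, and it is $O(e^{-Y}\|g\|)$ along them. The oscillation of $u$ on each circle is $O(\|g\|+Y)$. Therefore
\[
\|\theta_g\|^2\le C_Y\|\theta_g\|+Ce^{-Y}\|g\|(\|g\|+Y).
\]
As $\sin\kappa$ is bounded over $\T_1$, we also have $\|g\|\le C\|\theta_g\|$. The constants $C$ do not depend on $Y$ or $s$. Fixing $Y$ large, we see that $g$ is bounded.

{\bf 2.} It follows that $P_s$ has a limit in $\mathcal P$, and this limit is not regular. So two turning points $a(s)$ and $b(s)$ tend to one point $\zeta_*$. Let $\kappa_*\in\{0,\pi\}$ be the limiting momentum at $\zeta_*$. On a small fixed disk around $\zeta_*$, the function $q_s=(\kappa-\kappa_*)^2$ is holomorphic. Its zeros are simple and tend to $\zeta_*$.

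For $s$ near $s_*$, there is a shortest path from $a(s)$ to $b(s)$ in the disk, for the metric $|q_s||d\zeta|^2$. It is unique, and it consists of straight segments joining distinct zeros of $q_s$; see \cite[\S\S8,\,14]{St}. Let $h(s)$ be the integral of $|\im(\sqrt{q_s}\,d\zeta)|$ along this path. By uniqueness, the path depends continuously on $s$. It has a bounded number of segments, and the length and the direction of a segment pass to the limit. So $h$ is continuous. Moreover, $h(s)\to0$ as $s\to s_*$.

Each segment lifts to a simple cycle $\gamma$ and contributes $\pi|S_\gamma(P_s)|$ to $h(s)$. By \eqref{flow}, $h(s)/s$ takes its values in the countable set $\{\pi S_\gamma(P):\gamma\in H_1(\Gamma,\Z)\}$. Hence it is constant, and so it is zero. Thus some simple cycle has zero action, and $P$ is resonant.
\end{proof}

\subsection{A formula for the limit}
Assume that $P_s$ exists for all $s\ge1$. By \eqref{incl} and Lemma~\ref{rough}, $\Lambda(P)$ consists of one number $\mathcal L(P)$, and
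\begin{equation}\label{formula}
\Bigl|\mathcal L(P)-\frac1s\log^+\|P_s\|\Bigr|\le\frac{C_d}s,\qquad s\ge1 .
\end{equation}
In particular, $\mathcal L$ is continuous on the set of such $P$.

This set has full measure. Indeed, the preimage of a horizontal circle is a primitive class, and it projects to zero modulo $2$. So a simple cycle is not even, and by Lemma~\ref{coord} its action vanishes only on a hypersurface.

\begin{Le}\label{isaction}
For almost every $P\in\mathcal P$, one has $\mathcal L(P)=S_\gamma(P)$ for some integer cycle $\gamma$.
\end{Le}
\begin{proof}
Let $P$ be non-resonant. Replacing $P$ by $P(\cdot+iy)$ adds $my$ to $S_\gamma$, where $2\pi m$ is the increment of $\re\kappa$ along $\gamma$. So the orbit of $P(\cdot+iy)$ is $P_s(\cdot+isy)$.

Choose a sequence $s\to\infty$ along which $\frac1s\log|p_l(s)|\to a_l\in[-\infty,\infty)$ for each $l$. Then
\[
\mathcal L(P(\cdot+iy))=\max\bigl(0,\max_l(a_l-ly)\bigr).
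\]
For all but finitely many $y$, this is either zero or attained at exactly one $l$. In the first case, take $\gamma=0$. In the second, $|P_s(\cdot+isy)|>2$ on $\R$ for some large $s$, and we use Lemma~\ref{rough}, \eqref{incl} and \eqref{flow}. Fubini's theorem completes the proof.
\end{proof}

\section{The proof of Theorem~\ref{T3}}\label{s:gen}

Take $Y$ and $\delta$ from the Comparison Principle, and $S$, $Z$ and $\Omega$ from section~\ref{s:var}.

\subsection{An algebraic model}
For large $d$, truncating $P$ and correcting by an element of $\Omega$ gives a polynomial $P'$ of degree at most $d$, close to $P$ on $\T_Y$, with $S(P')=S(P)$. A level set of the imaginary part of a holomorphic submersion is nowhere contained in a complex hypersurface. So we may take $P'\in\mathcal P^{reg}$. Let $\mathcal U\subset\mathcal P^{reg}$ be a small neighborhood of $P'$. Its elements are $\delta$-close to $P$ on $\T_Y$, and $S(\mathcal U)$ is a neighborhood of $S(P)$.

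Let $\Gamma'$ be the curve of $P'$. Call a class in $H_1(\Gamma',\Z)$ {\it inner} if it has a representative over $\T_Y$. We make two observations.
\begin{itemize}
\item If $\gamma$ is not inner, then $dS_\gamma$ is not a linear combination of the components of $dS$. Indeed, the even homology is spanned by an inner class. By Lemma~\ref{coord}, such a relation would make a nonzero multiple of $\gamma$ inner. But $H_1(\Gamma',\Gamma'_Y;\Z)$ has no torsion.
\item If a simple class is inner, its representative is simple in $\Gamma'_Y$. Indeed, a horizontal circle and the circles around the turning points form a basis of the homology of the punctured cylinder.
\end{itemize}

Let $Q$ be non-resonant and so close to $P$ that $S(Q)\in S(\mathcal U)$. By these observations, almost every point $Q'$ of the level set $\{S=S(Q)\}\subset\mathcal U$ is non-resonant. For such a point, the Comparison Principle gives
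\begin{equation}\label{model}
\Lambda(Q)=\Lambda(Q')=\{\mathcal L(Q')\}.
\end{equation}
It also shows that $\mathcal L=F\circ S$ on the non-resonant part of $\mathcal U$, for some function $F$.

\subsection{Convexity}
The functions $Q'\mapsto L(\e,M_{Q'})$ are plurisubharmonic and uniformly bounded on $\mathcal U$. They converge almost everywhere to $F\circ S$. So $F\circ S$ agrees almost everywhere with a plurisubharmonic function. This function depends only on $\im Z$, and therefore it is a convex function of $S$. As $\mathcal L$ is continuous on the non-resonant set, the agreement holds on all of this set. Thus we may take $F$ convex and, after shrinking $\mathcal U$, Lipschitz.

By Lemma~\ref{isaction}, the sets $\{F\circ S=S_\gamma\}$ cover almost all of $\mathcal U$. At almost every point of such a set, $d(F\circ S)=dS_\gamma$. If the set has positive measure, the first observation shows that $\gamma$ is inner. Then $S_\gamma$ is a tangent linear function of $F$. These linear functions lie in a lattice and have bounded gradients, so there are finitely many. Being convex, $F$ is their maximum. With \eqref{model}, this proves Theorem~\ref{T3}.\qed

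\section{The Schr\"odinger equation}\label{s:schr}

The transfer matrices of \eqref{eq} form an adiabatic family with symbol $P_E=\Delta(E-W)$. The momentum is $\kappa=k(E-W)$, where $k$ is the Bloch quasi-momentum of $H_0$. We use two standard facts. As $|t|\to\infty$,
\[
\Delta(t)=2\cos\sqrt t+O\bigl(|t|^{-1/2}e^{|\im\sqrt t|}\bigr).
\]
In a sector around the negative axis, $k'(t)=\pm(1+o(1))/(2\sqrt t)$.

\subsection{Regularity}
\begin{Le}\label{PEreg}
If $E$ is regular, so is $P_E$.
\end{Le}
\begin{proof}
By (V), the zeros of $\Delta^2-4$ are simple. So the turning points are simple. Fix a small $\beta>0$. For large $|\im\zeta|$, one has $|P_E^2-4|\ge c(\beta)>0$ unless $|\sqrt{E-W}-\pi n|<\beta$ for some $n\ge1$. For a given large $n$, this happens on $d_++d_-$ sets of diameter $O(\beta/n)$, located at the heights $|\im\zeta|=\frac2{d_\pm}\log n+O(1)$. So the excluded heights occupy a set of measure $O(\beta)$ in each distant unit interval.
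\end{proof}

\subsection{Resonant energies}
\begin{Le}\label{nonres}
The action of a simple cycle is not constant on any disk of regular energies.
\end{Le}
\begin{proof}
Assume the contrary. Then $I(E)=\oint_\gamma k'(E-W)\,d\zeta$ vanishes identically. Let $a(E)$ and $b(E)$ be the ends of $\gamma$. Continue $\gamma$, $a$ and $b$ along any path of regular energies which finally goes to $-\infty$ along $\R$. We first show that $a$ and $b$ go to the same end of $\T_\infty$.

{\bf 1.} Take a large $R$ in a gap of $H_0$. All along the path, the set where $E-W\in[R,\infty)$ consists of $d_++d_-$ disjoint slits going to infinity. We can keep $\gamma$ off these slits. For $-E$ large, their complement retracts onto a graph containing all its turning points. The graph consists of
\begin{itemize}
\item the $d_++d_-$ arcs on which $E-W\in[E/2,R)$;
\item the two closed curves on which $|W|=|E|/2$;
\item a vertical segment $J$ joining these two curves.
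\end{itemize}
It moves by isotopy as $E\to-\infty$. So $\gamma$ is a fixed integer combination of lifts of its edges. As $J$ disconnects the graph, the two lifts of $J$ have opposite coefficients $m$ and $-m$.

On the arcs, $|d\zeta|\le C|dt|/|E|$, where $t=E-W$. Also, $\int_{E/2}^R|k'|\,dt=O(|E|^{1/2})$. So the arcs contribute $O(|E|^{-1/2})$ to $I$, and so do the closed curves. On all but a vanishing proportion of $J$, one has $W=o(E)$. Hence
\[
|I(E)|=\Bigl(|m|\Bigl(\frac1{d_+}+\frac1{d_-}\Bigr)+o(1)\Bigr)\frac{\log|E|}{|E|^{1/2}},
\]
and $m=0$.

{\bf 2.} The covering is trivial over the real circle, which crosses $J$. Modulo $2$, $m$ is the number of excursions of $\gamma$ above this circle which return on the other sheet. Close the projection of each excursion along the circle. The excursion changes sheet exactly when the resulting loop surrounds an odd number of turning points, counted with multiplicity. So $m$ has the parity of the number of ends of $\gamma$ above the circle. Thus $a$ and $b$ are on the same side.

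{\bf 3.} We have $W(a)=E-E_l$ and $W(b)=E-E_{l'}$ for some $l,l'$. So $e^{i(a-b)}$ is an algebraic function of $E$, bounded on bounded sets. By the previous step, all its branches are bounded at infinity. Hence $a-b$ is a constant $\alpha\notin2\pi\Z$. Then $W(\cdot+\alpha)-W$ is constant, so $e^{ij\alpha}=1$ whenever $W_j\ne0$. This contradicts (W).
\end{proof}

\subsection{The proof of Theorem~\ref{T1} and Corollary~\ref{C1}}
By Lemma~\ref{nonres}, the resonant energies lie on countably many analytic arcs. At the other regular energies, Lemma~\ref{PEreg} and Theorem~\ref{T3} give the convergence and the local formula. The functions $\Theta(\cdot,\e)$ are subharmonic, non-negative and locally uniformly bounded. So they converge in $L^1_{loc}(\C)$ to a locally bounded subharmonic function $\Theta_0$. Two subharmonic functions which agree almost everywhere are equal. This proves Theorem~\ref{T1}.

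The Riesz measures converge vaguely, and $z\mapsto\log|\cdot-z|$ is continuous with values in $L^1_{loc}(\R)$. By the Riesz representation, the convergence also holds in $L^1_{loc}(\R)$. Apply this to $W(\cdot+iy)$ for each $y$. Convexity in $y$ gives equicontinuity in $y$, and Corollary~\ref{C1} follows.\qed

\subsection{The proof of Theorem~\ref{T2}}
The eigenvalues are the zeros of $D_N=\tr A_\e^{(N)}(\zeta)-2\cos\vartheta$. Let $\mu^{\pm1}$ be the eigenvalues of $A_\e^{(N)}(\zeta)$, with $|\mu|\ge1$. Then
\[
\log|D_N|=\log|\mu|+\log|1-e^{i\vartheta}/\mu|+\log|1-e^{-i\vartheta}/\mu|.
\]
The last two terms are bounded in $L^2(d\vartheta)$. The function $\frac1N\log|\mu|$ is subharmonic in $\zeta$, and it is bounded on $\T_1$ locally uniformly in $E$. So its $n$-th Fourier coefficient on $\R$ is $O(1/n)$; see \cite[Ch.~4]{B}. It is $2\pi/N$-periodic, and its mean is $\Theta(E,2\pi/N)$. Therefore
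\[
\iint\Bigl|\frac1N\log|D_N|-\Theta(E,2\pi/N)\Bigr|^2d\zeta\,d\vartheta=O(N^{-2}).
\]
Integrate over a disk of energies and sum over $N$. For almost all $(\zeta,\vartheta)$, we get $\frac1N\log|D_N|\to\Theta_0$ in $L^1_{loc}(\C)$. Taking Laplacians gives $\nu_N\to\nu$.

As $\Theta_0$ is locally bounded, $\nu$ has no atoms. The Laplacian of a maximum of finitely many harmonic functions $S_{\gamma_j}$ is carried by the arcs where the maximum passes from one function $S_{\gamma_1}$ to another $S_{\gamma_2}$. Its density there is $|\nabla S_{\gamma_1-\gamma_2}|$. This is the stated formula.\qed

\section{The proof of the Comparison Principle}\label{s:cp}

\subsection{The four tools}
Matrices denoted by $A$, $B$, $G$ and $H$ are holomorphic and have determinant $1$. A {\it gauge transformation} replaces $A$ by $G(\cdot+\e)^{-1}AG$, where $G(\cdot+2\pi)=\pm G$. It does not change $L(\e,A)$.

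\begin{Le}[The Stability Lemma]\label{stab}
For each $C_0$, there is $K>0$ with the following property. If $A_\e$ and $B_\e$ are bounded by $C_0$ on $\T_1$, and $\|A_\e-B_\e\|\le e^{-K/\e}$ there, then $L(\e,A_\e)-L(\e,B_\e)\to0$.
\end{Le}

Fix a regular symbol $P$. Take $K$ for $C_0=\sup_{\T_1}|P|+4$, and take $c$ from Definition~\ref{reg}. There is $\xi_0\in(0,1]$, depending only on $c$, such that
\begin{equation}\label{xi}
|1-e^{i\xi\pm2i\kappa}|\ge\xi_0\quad\text{if }\ \xi\in[-\xi_0,\xi_0]\ \text{ and }\ |4\sin^2\kappa|\ge c/2 .
\end{equation}
Choose a height $Y_0$ as in Definition~\ref{reg} so that $\T_{Y_0}$ contains a turning point and
\begin{equation}\label{Y0}
\xi_0(Y_0-1)\ge2K+2 .
\end{equation}
Put $Y_j=Y_0+j\sigma$ and $Y=Y_3$. Here, $\sigma>0$ is so small that $|P^2-4|\ge3c/4$ for $Y_{-3}\le|\im\zeta|\le Y_3$.

In the next three lemmas, $Q$ ranges over a fixed small neighborhood of $P$ in the uniform norm on $\T_Y$, and $\e$ is sufficiently small. Constants may depend on $P$, $Y$ and the given number $R$, but not on $Q$, $A$ or $\e$.

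\begin{Le}[The Monodromization Lemma]\label{mono}
Let $\tr A=Q$ and $\|A-M_Q\|\le R\e$ on $\T_Y$. Define $\e'$ by $1/\e'=1/\e-1/2\pi$. There is a matrix $A'=M_Q+O(\e)$ on $\T_{Y_2}$ such that
\[
S(\tr A')=\frac{\e'}\e\,S(Q)+O(\e^2).
\]
Moreover, let $\|B-A\|\le\beta$ on $\T_1$, with $\beta$ small. Then there is $B'=A'+O(\beta)$ on $\T_1$ such that $L(\e',B')=\frac{\e'}\e L(\e,B)$.
\end{Le}

\begin{Le}[The Reduction Lemma]\label{red}
Let $\|A-M_Q\|\le R\e$ on $\T_{Y_2}$, and let $S(\tr A)=S(Q)$. On $\T_{Y_1}$, a bounded gauge transformation turns $A$ into $M_{Q+\e g}+O(\e^2)$, where
\[
g\in\Omega,\qquad \|g\|\le R_0,\qquad S(Q+\e g)=S(Q)+O(\e^2).
\]
The constant $R_0$ does not depend on $R$.
\end{Le}

These two operations lose part of the strip. The last one restores it, at the cost of an error too small to matter.

\begin{Le}[The Extension Lemma]\label{ext}
Let $\|A-M_Q\|\le R\e^2$ on $\T_{Y_1}$. On $\T_1$, a bounded gauge transformation turns $A$ into
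\[
M_Qe^h+O\bigl(e^{-(2K+2)/\e}\bigr).
\]
Here, $h$ is a traceless trigonometric polynomial of bounded degree, with coefficients $O(\e^2)$.
\end{Le}

\subsection{The reference symbols}
Fix a real subspace of $\Omega$ on which $dS(P)$ is an isomorphism onto $\mathcal H$. For $t\in[0,1]$ and $x$ near $S(P)$, the implicit function theorem gives a unique small $g$ in this subspace such that
\[
Q(t,x)=(1-t)P_0+tP_1+g\quad\text{satisfies}\quad S(Q(t,x))=x.
\]
On $\T_Y$, one has $\partial_tQ=O(\delta)$ and $\partial_xQ=O(1)$. We shall construct steps $\e_j\in[\e,2\e]$ and matrices
\begin{equation}\label{state}
A_j=M_{Q(t_j,x_j)+\e_jg_j}\,e^{h_j},\qquad S(\tr A_j)=x_j+O(\e^2),
\end{equation}
with $g_j$ as in Lemma~\ref{red} and $h_j$ as in Lemma~\ref{ext}. These matrices are holomorphic on all of $\T_\infty$.

\subsection{The first step}
Let $A_\e=A+O(\e)$ be an adiabatic family with symbol $P_0$. Letting $e^{i\kappa}$ act as $A$, we view vector functions on a neighborhood of $\overline{\T_Y}$ as sections of a line bundle on the smooth curve above it. Line bundles on open Riemann surfaces are trivial \cite[\S30]{Fo}. A trivializing section is a periodic vector $v$ such that the matrix with columns $-Av$ and $v$ is invertible. Divided by the square root of its determinant, this matrix turns $A_\e$ into $M_{P_0}+O(\e)$.

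Let $x_0=S(P_0)+O(\e)$ be the action vector of the new trace. Put $t_0=0$ and $\e_0=\e$. Lemma~\ref{red} with $Q=Q(0,x_0)$, followed by Lemma~\ref{ext}, gives $A_0$. Only in this step do the constants depend on the family.

\subsection{The iteration}
We use steps of two kinds.
\begin{itemize}
\item First, we make $n_1=\lceil\delta/\e\rceil$ steps with $t_{j+1}=t_j+1/n_1$, $\e_{j+1}=\e_j$ and $A_j'=A_j$.
\item Then, we make $n_2=\lfloor2\pi(1-1/s)/\e\rfloor$ steps with $t_{j+1}=1$. Here, $\e_{j+1}=\e_j'$ and $A_j'$ are given by Lemma~\ref{mono}.
\end{itemize}
In both cases, we set $x_{j+1}=S(\tr A_j')$. We apply Lemma~\ref{red} to $A_j'$ with $Q=Q(t_{j+1},x_{j+1})$, apply Lemma~\ref{ext}, and drop the exponentially small term. The result is $A_{j+1}$.

The constants do not grow with $j$. Indeed, $\|g_j\|\le R_0$, and $\|h_j\|\le\e$ on $\T_Y$ for small $\e$. So the number $R$ used in each lemma depends only on $P$, $Y$ and $R_0$. Furthermore,
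\[
x_{j+1}=\frac{\e_{j+1}}{\e_j}\,x_j+O(\e^2),\qquad\text{whence}\qquad x_j=\frac{\e_j}\e\,S(P_0)+O(\e).
\]
So all the symbols stay in the admissible neighborhood of $P$, if $\delta$ is small.

After $n=n_1+n_2\le8\delta/\e$ steps, we have $\e_n/\e=s+O(\e)$ and $x_n=S(P_1)+O(\e)$. Then $Q(1,x_n)-P_1$ is an element of $\Omega$ of size $O(\e)$. By \eqref{state}, the pairs $(\e_n,A_n)$ form an adiabatic family with symbol $P_1$.

\subsection{The dropped terms}
On $\T_1$, repeat the same operations without dropping anything. That is, use the same gauge matrices, and use the second part of Lemma~\ref{mono}. We get matrices $B_j$ such that
\[
L(\e_j,B_j)=\frac{\e_j}\e\,L(\e,A_\e),\qquad
\|B_{j+1}-A_{j+1}\|\le C\|B_j-A_j\|+Ce^{-(K+1)/\e},
\]
and $B_0-A_0=O(e^{-(K+1)/\e})$. The constant $C\ge2$ depends neither on $\delta$ nor on the family. Choose $\delta$ so that $8\delta\log C<1$. Then $\|B_j-A_j\|\le e^{-K/\e}$ for all $j\le n$ and all small $\e$. By the Stability Lemma,
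\[
L(\e_n,A_n)=s\,L(\e,A_\e)+o(1).
\]
This proves the Comparison Principle.\qed

\section{The proofs of the four lemmas}\label{s:tools}

\subsection{Preliminaries}
We use three simple facts.

{\bf (a)} If $A$ is $\beta$-close to $M_Q$, then $H^{-1}AH=M_{\tr A}$ with $H=1+O(\beta)$. Indeed, take the matrix with columns $-Ae_2$ and $e_2$, and normalize its determinant.

{\bf (b)} Let $f$ be holomorphic on the curve of $Q$, or on its lift over the strip in $\C$. Put $f^*(\zeta,\kappa)=f(\zeta,-\kappa)$. The matrix
\[
f(M_Q)=\frac{f+f^*}2+\frac{f-f^*}{2i\sin\kappa}\,(M_Q-\cos\kappa)
\]
is holomorphic in $\zeta$, commutes with $M_Q$, and has determinant $ff^*$. Every holomorphic matrix commuting with $M_Q$ has this form. Assume that $ff^*=1$, $G=f(M_Q)+O(\e)$ and $A=M_Q+O(\e)$. Computing in an eigenbasis of $M_Q$, we get, on a slightly narrower strip,
\begin{equation}\label{trace}
\tr\bigl(G(\cdot+\e)^{-1}AG\bigr)=\tr A-2i\e\sin\kappa\,\frac{f'}f+O(\e^2).
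\end{equation}

{\bf (c)} Let $6\le\ell\le2\pi$, and let $B=1+O(\beta)$ on the bounded parts of a horizontal strip, with $\beta$ small. Then $H(\zeta-\ell)=B(\zeta)H(\zeta)$ has a solution in the same strip, with $H=1+O(\beta)$ on bounded parts.

This is Cartan's lemma. Indeed, consider the equation $U(\zeta-\ell)-U(\zeta)=F(\zeta)$ for $|\re\zeta|<1$, with $U$ holomorphic for $-\ell-1<\re\zeta<1$. It has a solution operator bounded in the uniform norm: use a cutoff in $\re\zeta$, and correct by a Cauchy transform on the quotient annulus. A Neumann series gives $H$, and the equation extends it to the whole strip. Its determinant is $\ell$-periodic and close to $1$, so it can be normalized.

\subsection{The proof of the Monodromization Lemma}
{\bf 1.} The solutions of $f(\zeta-2\pi,\kappa)=e^{i\kappa}f(\zeta,\kappa)$ are the sections of a line bundle on the curve of $P$. So there is a solution without zeros. Divide it by $\sqrt{ff^*}$. Then $G_0=f(M_P)$ satisfies $G_0(\cdot-2\pi)=\pm M_PG_0$.

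For $Q$ near $P$, fact (c) gives a nearby solution $G_1$ of the same equation with $M_Q$ in place of $M_P$. The matrix $G_1^{-1}M_QG_1$ is periodic and close to $M_Q$. By (a), we can multiply $G_1$ on the right by a periodic matrix so that it commutes with $M_Q$. Thus we obtain $f(M_Q)$, bounded on bounded sets uniformly in $Q$, with
\begin{equation}\label{f}
ff^*=1,\qquad f(\zeta-2\pi,\kappa)=\pm e^{i\kappa}f(\zeta,\kappa).
\end{equation}

{\bf 2.} Let $\ell=2\pi-\e$. Correcting $f(M_Q)(2\pi\zeta/\ell)$ by means of (c), we find $G$ such that
\begin{equation}\label{G}
G(\zeta-\ell)=\pm A(\zeta)G(\zeta).
\end{equation}
On the bounded parts of a slightly narrower strip, $G=f(M_Q)+O(\e)$. Since $A(\zeta-\ell)=A(\zeta+\e)$, the matrix $\tilde A=G(\cdot+\e)^{-1}AG$ is $\ell$-periodic. Put $A'(\zeta)=\tilde A(\ell\zeta/2\pi)$. It is $2\pi$-periodic, and the step becomes $2\pi\e/\ell=\e'$.

Clearly, $A'=M_Q+O(\e)$. By \eqref{trace}, $\tr A'=Q+\e g+O(\e^2)$, where
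\[
\theta_g=i\,d\log f-\frac{\zeta\,d\kappa}{2\pi}.
\]
Lift a loop $\gamma$ to a path from $(\zeta_0,\kappa_0)$ to $(\zeta_0+2\pi n,\kappa_0)$. By \eqref{f}, $\log|f|$ increases by $n\,\im\kappa_0$ along it. Also, $\im(\zeta\,d\kappa)=d(\re\zeta\,\im\kappa)-\eta$. Hence
\[
\im\oint_\gamma\theta_g=n\,\im\kappa_0-n\,\im\kappa_0+S_\gamma(Q)=S_\gamma(Q).
\]
By \eqref{theta}, $S(\tr A')=(1+\e/2\pi)S(Q)+O(\e^2)$, as claimed.

{\bf 3.} Let $B$ be $\beta$-close to $A$ on $\T_1$. By (c), equation \eqref{G} for $B$ has a solution $G_B=G\cdot(1+O(\beta))$. Define $\tilde B$ and $B'$ from $G_B$ as above. Then $B'=A'+O(\beta)$. Iterating \eqref{G}, we get
\[
\tilde B^{(n)}(\zeta)=\pm G_B(\zeta+n\e-m\ell)^{-1}B^{(n+m)}(\zeta)\,G_B(\zeta).
\]
For $m=\lfloor n\e/\ell\rfloor$, the outer factors stay bounded as $n\to\infty$. So, at almost every real $\zeta$, the exponent of $\tilde B$ is $1+\e/\ell=\e'/\e$ times that of $B$. This pointwise exponent has both periods $2\pi$ and $\ell$, so its means over them agree. Hence $L(\e',B')=\frac{\e'}\e L(\e,B)$.\qed

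\subsection{The proof of the Reduction Lemma}
Write $\tr A=Q+\e g_1$. The equality of the actions gives $\im[\theta_{g_1}]=O(\e)$. The odd integer classes form a lattice of full rank in $\mathcal H$. So there is $g\in\Omega$, bounded independently of $R$, such that all the periods of $\theta_{g_1-g}$ lie in $2\pi\Z$. Then $\im[\theta_g]=O(\e)$, which gives the assertion about $S$.

Let $f=\exp(i\int\theta_{g_1-g})$, the integral starting at a turning point. This function is single valued and bounded, and $ff^*=1$. The gauge matrix $f(M_Q)$ turns $A$ into a matrix $M_Q+O(\e)$. By \eqref{trace}, its trace is $Q+\e g+O(\e^2)$. Finally, use the matrix $H=1+O(\e)$ from (a) as a gauge matrix. Since $H(\cdot+\e)-H=O(\e^2)$ on $\T_{Y_1}$, we obtain $M_{Q+\e g}+O(\e^2)$.\qed

\subsection{The proof of the Extension Lemma}
Write $M=M_Q$ and $M^\circ=M-Q/2$. For $r=\sum r_ne^{in\zeta}$, let $\|r\|_*=\sum2\cosh(nY_0)\|r_n\|$. This is the sum of the Wiener norms on the two circles $|\im\zeta|=Y_0$, and it is submultiplicative. We have $A=Me^r$ with $r$ traceless and $\|r\|_*\le R_1\e^2$. For small traceless $X$, set
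\begin{gather*}
F(X)=\log\bigl(M^{-1}e^{-X(\cdot+\e)}Ae^X\bigr)=r+TX+\mathcal N(X),\\
TX=X-M^{-1}X(\cdot+\e)M .
\end{gather*}
Here, $\mathcal N(0)=0$ and $\|d\mathcal N(X)\|\le C(\|X\|_*+\|r\|_*)$. Let $\Pi$ be the projection onto the harmonics $n_0<|n|\le\xi_0/\e$. The constant $n_0$ will be chosen large.

{\bf 1.} We construct a linear map $\mathcal R$ on the range of $\Pi$ such that
\begin{equation}\label{R}
\|\mathcal R\|\le\frac C{n_0\e},\qquad \|T\mathcal R-1\|\le\frac C{n_0}.
\end{equation}
As the norm is a weighted $\ell^1$ norm, it suffices to treat one harmonic $u=u_ne^{in\zeta}$. Let $n>0$; the other sign is symmetric.

On the annulus $|\im\zeta+Y_0|\le2\sigma$, conjugation by $M$ has the eigenvalues $1$ and $e^{\pm2i\kappa}$ on traceless matrices. The first eigenvector is $M^\circ$. By \eqref{xi}, we can write there
\begin{equation}\label{split}
u_n=a(\zeta)M^\circ+X_n(\zeta)-e^{in\e}M^{-1}X_n(\zeta)M,
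\end{equation}
where the scalar $a$ and the traceless matrix $X_n$ are holomorphic and $O(\|u_n\|)$. Truncate their Fourier series to the harmonics $|j|\le n/2$, and call the results $a^\flat$ and $X_n^\flat$. Let $\phi$ be the trigonometric polynomial with harmonics in $[n/2,3n/2]$ such that $\phi-\phi(\cdot+\e)=a^\flat e^{in\zeta}$. Put
\[
\mathcal Ru=\phi M^\circ+X_n^\flat e^{in\zeta}.
\]
Since $n\e\le1$, we have $\|\phi\|_*\le C\|u\|_*/(n\e)$. This gives the first bound in \eqref{R}.

The difference $T\mathcal Ru-u$ has three sources.
\begin{itemize}
\item The shift of the argument of $M^\circ$ contributes $O(\e\|\phi\|_*)=O(\|u\|_*/n)$.
\item The shift of the argument of $X_n^\flat$ contributes $O(\e\|u\|_*)$.
\item The truncation in \eqref{split} contributes $O(e^{-\sigma n/2}\|u\|_*)$ on the circle $\im\zeta=-Y_0$. On the other circle, all the terms are $O(e^{-nY_0}\|u\|_*)$, because $a^\flat e^{in\zeta}$ and $X_n^\flat e^{in\zeta}$ have no harmonics below $n/2$.
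\end{itemize}
This proves \eqref{R}.

{\bf 2.} On the ball $\|u\|_*\le2R_1\e^2$ in the range of $\Pi$, the map $u\mapsto u-\Pi F(\mathcal Ru)$ has Lipschitz constant at most $C/n_0+CR_1/n_0^2$. Fix $n_0$ so that this is less than $1/2$. The map sends $0$ to $-\Pi r$, so it has a fixed point $u$ in the ball.

For $X=\mathcal Ru=O(\e)$, we get $\Pi F(X)=0$ and $\|F(X)\|_*=O(\e^2)$. Thus $F(X)=h+\rho$, where $h$ has degree at most $n_0$ and $\rho$ has only harmonics $|n|>\xi_0/\e$. On $\T_1$, one has $\|\rho\|\le e^{-\xi_0(Y_0-1)/\e}$. By \eqref{Y0}, the gauge matrix $e^X$ has the required property.\qed

\subsection{The proof of the Stability Lemma}
Let $N=\lfloor2\pi/\e\rfloor$ and $u_j=\frac1N\log\|A_\e^{(jN)}\|$. Take $K>4\pi\log C_0$. Then $u_1$ and $u_2$ change by $o(1)$, uniformly, when $A_\e$ is replaced by $B_\e$. We show that these two functions determine the exponent.

{\bf 1.} The functions $u_1$ and $u_2$ are subharmonic and bounded, so their Riesz masses in $\T_{1/2}$ are bounded. Fix a small $\beta>0$. By the Hardy--Littlewood inequality, there is $y=y(\e)\in(-\beta,\beta)$ such that each strip $|\im\zeta-y|<r$ carries mass at most $Cr/\beta$. By the Riesz representation, $u_1$ and $u_2$ are equicontinuous on the lines $\im\zeta=y(\e)$.

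The exponents are convex and bounded in $y$, so passing to these lines changes them by $O(\beta)$. Take a subsequence along which $u_1$ and $u_2$ converge uniformly on these lines, and let $t=\lim(u_2-u_1)$. It suffices to prove that $t^+=\max(t,0)$ is constant and that the exponent tends to $t^+$. The same argument then applies to $B_\e$.

{\bf 2.} The number $2\log\|g_1g_2^{-1}\|$ is the distance between the images of a base point of hyperbolic space under $g_1^{-1}$ and $g_2^{-1}$. For any four points of this space, consider the three sums of distances obtained by pairing them. The two largest sums differ by a bounded amount.

Apply this to the matrices $A_\e^{(mN)}(\zeta)$ with $m=0,j-1,j,j+1$, and recall that $N\e=2\pi+O(\e)$. Put $w_j=u_j(\zeta)-u_{j-1}(\zeta)$. We find that the two largest of the numbers
\begin{equation}\label{four}
w_{j+1},\qquad t(\zeta+(j-1)N\e),\qquad -w_j
\end{equation}
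differ by $o(1)$, uniformly in $j$ and $\zeta$. Also, $w_1\ge0$.

{\bf 3.} First, let $j$ be bounded. Then the middle number in \eqref{four} is $t(\zeta)+o(1)$. If $t(\zeta)>0$, induction gives $w_{j+1}=t(\zeta)+o(1)$. If $t(\zeta)\le0$, then $u_{j+1}\le\max(u_j,u_{j-1})+o(1)$. In both cases,
\[
|u_j-jt^+|\le C+o(1),
\]
uniformly on the line, with $C$ independent of $j$. On the other hand, $|u_j(\zeta+n\e)-u_j(\zeta)|\le2\log C_0$ for $0\le n\le N$. As $j$ is arbitrary, $t^+$ is constant.

If $t^+>0$, the induction in \eqref{four} works for all $j$ at once, and the exponent is $t^++o(1)$. If $t^+=0$, the exponent is at most $\sup u_j/j$ for each $j$, so it tends to $0$.\qed

\end{document}
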